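# Boundedness of K-semistable degenerations and wall crossing without a volume bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the K-semistable degenerations of a bounded family of couples remain bounded when the boundary coefficients vary, even if the anticanonical volume tends to zero. A lower bound for the α-invariant of the special fibre suffices. We deduce a finite semi-algebraic chamber decomposition for K-semistability, K-polystability and K-moduli, with no hypothesis on volumes or proportionality. This proves three conjectures of Liu and Zhou.

## 1. Introduction

We work over $\mathbb C$. A *couple* $(X;D_1,\dots,D_k)$ is a normal projective variety with effective Weil divisors $D_j$. For $x\in[0,1]^k$ put $D(x)=\sum x_jD_j$.

A set $\mathcal B$ of $n$-dimensional couples is *bounded* if there is a number $r$ such that each member has a very ample divisor $A$ with $A^n\le r$ and $A^{n-1}\cdot D_j\le r$. Equivalently, the members are fibres of a family of finite type. Multiplicities are counted, as in [Z25] and in the proofs of [LZ].

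Let $\mathcal X\to C$ be a flat projective family of normal varieties over a smooth pointed curve $(C,0)$, with effective Weil divisors $\mathcal D_j$ containing no fibre. We call it a *log Fano family at $x$* if $K_{\mathcal X}+\mathcal D(x)$ is $\mathbb R$-Cartier and all fibres are klt log Fano pairs at $x$.

Consider all such families, for all $x$, whose fibres over $C\setminus0$ lie in $\mathcal B$. Among their special fibres $(Y;B_1,\dots,B_k)$, let

- $\mathcal B[\alpha]$ be the set of those with $\alpha(Y,B(x))\ge\alpha$;
- $\widehat{\mathcal B}$ be the set of those with $(Y,B(x))$ K-semistable.

Then $\widehat{\mathcal B}\subset\mathcal B[1/(n+1)]$.

### Previous results

When every $D_j$ is proportional to $-K_X$, boundedness and finiteness of chambers are due to Ascher–DeVleming–Liu, Zhou and Loginov–Zhou [ADL, Z23a, LoZ, Z23b].

In general, Liu and Zhou [LZ, Theorem 1.1] obtain a finite semi-algebraic chamber decomposition of a rational polytope $P$ under the hypothesis
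$$\operatorname{vol}(-K_X-D(x))\ge\epsilon>0\quad\text{for all members and all }x\in P.$$
Without this hypothesis they prove that there are finitely many K-semistable domains. They conjecture that the chamber decomposition still exists, that every K-semistable domain is semi-algebraic, and that the K-semistable degenerations are bounded [LZ, Conjectures 1.12–1.14].

Zhou [Z25] later obtained the chamber decomposition assuming that certain enlargements of $\widehat{\mathcal B}$ are bounded. He left the boundedness as a conjecture, and asked whether there are only finitely many K-moduli compactifications. To our knowledge these are the best previous results.

### New results

**Theorem A.** *If $\mathcal B$ is bounded and $\alpha>0$, then $\mathcal B[\alpha]$ is bounded. In particular, $\widehat{\mathcal B}$ is bounded.*

**Theorem B.** *Let $\mathcal B$ be bounded and let $P\subset[0,1]^k$ be a rational polytope. There is a finite partition of $P$ into semi-algebraic sets, defined over $\mathbb Q$ and homeomorphic to open cubes, with the following property. For every member of $\mathcal B$, each of the conditions that $(X,D(x))$ be log Fano, K-semistable log Fano, or K-polystable log Fano is constant on each part.*

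In particular, every K-semistable domain is semi-algebraic. For $k=1$ there are finitely many walls in the whole interval, and they are algebraic numbers. The two theorems prove all three conjectures above.

**Corollary C.** *For every bounded set of couples, the reduced K-moduli stacks and good moduli spaces of [LZ, §9.2] are constant on the parts of a finite semi-algebraic partition of $P$. Hence only finitely many K-moduli compactifications occur.*

Theorem A does not follow from the volume polynomial and the α-invariant alone. Let $D$ be the sum of two disjoint sections of the Hirzebruch surface $\mathbb F_e$. For $0<\epsilon\le1/e$, the pair $(\mathbb F_e,(1-\epsilon)D)$ has volume $8\epsilon$ and α-invariant $1/(2+e\epsilon)\ge1/3$. These couples are unbounded. So the proof must use the fact that $Y$ is a degeneration.

### Method

We write $x$ as a convex combination of vertices of the log Fano polytope. Ordering the vertices by weight gives a tower of fibrations of the generic fibre. Going up this tower, we construct complements of bounded index whose lc places agree with $\operatorname{ord}_Y$ on larger and larger subfields. At the top the complement is klt on $Y$, and Birkar's boundedness theorem applies.

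Lemma 3.3 is related to the ACC arguments of [ADL, Z23a, LoZ]. Lemma 5.2 adapts the S-completeness construction of [ABHLX, ABB+]. Skeleta are as in [NX]. Section 7 uses the Hilbert–Mumford method of [LWX, LZ].

## 2. Results that we use

We freely use inversion of adjunction, Kawamata–Viehweg vanishing, the cone theorem [KM], and ACC for log canonical thresholds [HMX]. From [BCHM] we use that any MMP can be run on a variety of Fano type, and that exceptional divisors of log discrepancy at most $1$ over a klt pair can be extracted.

**(Q1) Complements** ([HLS, Theorem 1.8], extending [B19, Theorem 1.8]). Fix $d$ and a DCC set $I\subset[0,1]$ whose closure lies in $\mathbb Q$. There is an integer $N$ with the following property. Let $V\to Z\ni z$ be a Fano type contraction with $V$ $\mathbb Q$-factorial of dimension $d$, and let $B$ have coefficients in $I$. Suppose that, over a neighbourhood of $z$, some $B'\ge B$ has $(V,B')$ lc and $K_V+B'\sim_{\mathbb R}0$. Then, over a neighbourhood of $z$, some $B^+\ge B$ has $(V,B^+)$ lc and $N(K_V+B^+)\sim0$.

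**(Q2) Boundedness.** Fano type varieties $V$ of dimension $n$ that carry a klt pair $(V,B)$ with $N(K_V+B)\sim0$ are bounded in terms of $n,N$ [B21, Corollary 1.2]. Klt Fano varieties of dimension $n$ with volume and α-invariant bounded below are bounded [J].

**(Q3) Bounded families.**

- In a bounded family of varieties of klt type, all $\mathbb Q$-Cartier Weil divisors have bounded Cartier index [HJ, Theorem 1.2].
- On a Fano type variety, a multiple of a nef Cartier divisor depending only on the dimension is free. It can be taken very ample if the divisor is ample [K93].
- Put $\operatorname{LF}(X)=\{x:(X,D(x))\text{ is log Fano}\}$. This set is defined by finitely many rational linear inequalities, some strict. It takes finitely many values on a bounded set of couples [LZ, Propositions 3.3, 3.5, 4.1].

By the first item and Noetherian induction, the top self-intersection of a fixed rational combination of $K_X$ and the $D_j$, when $\mathbb Q$-Cartier, takes finitely many values on a bounded set of couples of klt type.

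We also use two elementary facts about a very ample $A$ on a normal $n$-fold $V$. First, $-K_V\cdot A^{n-1}\le2+(n-1)A^n$. Second, an effective divisor of degree $e$ is bounded above by a member of $|eA|$.

**(Q4) K-stability.** A log Fano pair is K-semistable exactly when $\delta\ge1$, and $\alpha\le\delta\le(n+1)\alpha$ [BJ].

A geometrically K-semistable log Fano $\mathbb Q$-pair over $\mathbb C(C)$ extends, after finite base change, to a log Fano family with K-semistable special fibre [BHLLX, LXZ].

For real coefficients, K-semistability is equivalent to nonnegativity of the Futaki invariants of special test configurations. If $\delta<1$, some special test configuration has negative Futaki invariant and a central fibre with the same $\delta$. See [LZ, Theorem 2.7], which rests on [BLZ, LXZ, LZ′]. As in [LZ], a K-semistable pair is K-polystable if every special test configuration with K-semistable central fibre is of product type.

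**(Q5) Weak semistable reduction** [AK, Theorems 0.3 and 2.1]. Consider a surjective morphism of projective varieties with geometrically integral generic fibre. After an alteration of the base and a modification of the total space, it becomes a flat toroidal morphism of strict toroidal embeddings, with reduced fibres and smooth base. The boundary can be made to contain the preimage of a given proper closed subset. Its pullback to a smooth curve whose generic point avoids the boundary of the base is again toroidal [AK, §6].

## 3. Models and skeleta

Let $(C,0)$ be a smooth affine pointed curve with function field $\mathbb K$, and let $\pi$ be a function with divisor $[0]$. We shrink $C$ around $0$ without comment.

A *model* is a normal variety $\mathcal X$, projective over $C$, such that

- $Y=\operatorname{div}\pi$ is a prime divisor, and
- $(\mathcal X,Y+\Theta^\circ)$ is plt for some big effective $\Theta^\circ\sim_{\mathbb Q}-K_{\mathcal X}$.

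Then $Y$ is normal and of Fano type, and $\mathcal X$ is of Fano type over $C$. The total space of a log Fano family is a model. Small modifications, birational contractions over $C$, and finite base changes of models are models.

Write $X$ for the generic fibre, $n=\dim X$, and $v=\operatorname{ord}_Y$. We identify divisors on $X$ with their closures, and sections with rational functions. Since $Y$ is principal, linear equivalences on $X$ extend to $\mathcal X$.

**Lemma 3.1.** *Let $V$ be of Fano type over an affine variety $S$. Let $Y=\operatorname{div}\sigma$ be a normal prime divisor, where $\sigma\in\mathcal O(S)$. Let $D$ be a $\mathbb Q$-Cartier integral divisor not containing $Y$. Then $\mathcal O_V(D)|_Y=\mathcal O_Y(D|_Y)$, and sections of $D|_Y$ lift if $D$ is nef. For a model, it suffices that $D|_Y$ be nef.*

*Proof.* The sheaf $\mathcal O_V(D)$ is Cohen–Macaulay [KM, 5.25], and $V$ is smooth at the codimension one points of $Y$. This gives the exact sequence
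$$0\to\mathcal O_V(D)\xrightarrow{\ \sigma\ }\mathcal O_V(D)\to\mathcal O_Y(D|_Y)\to0.$$
If $D$ is nef, then $H^1(V,D)=0$. For a model with $D|_Y$ nef we have $H^1(Y,D|_Y)=0$, so $H^1(V,D)$ vanishes near $0$ by Nakayama's lemma. ∎

For $\Xi\sim_{\mathbb R}-K_X$, not necessarily effective, let $a_\Xi(w)$ be the log discrepancy of $w$ with respect to $(\mathcal X,Y+\Xi)$. It is affine in $\Xi$, and it is unchanged by small modifications and birational contractions. If $v(g)=0$, then
$$a_{\Xi+t\operatorname{div}g}(w)=a_\Xi(w)-t\,w(g).\tag{1}$$

An *$N$-complement* is a divisor $\Theta\in\frac1N|-NK_X|$ such that $(\mathcal X,Y+\Theta)$ is lc. We call $N$ its index. Its *skeleton* $\operatorname{Sk}(\Theta)$ is the set of quasi-monomial valuations $w$ that extend $\operatorname{ord}_0$ and satisfy $a_\Theta(w)=0$. It contains $v$. An average of complements is a complement, and its skeleton is the intersection of their skeleta.

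**Lemma 3.2.** *Let $\Theta$ be an $N$-complement, with $N\ge2$.*

1. *$\operatorname{Sk}(\Theta)$ is a connected polyhedral complex with dense divisorial points. Every lc place of $(\mathcal X,Y+\Theta)$ is a limit of multiples of its points. The functions $w(g)$ and $a_\Xi(w)$ are continuous on the cone of lc places.*
2. *If $V\subset\mathbb K(X)$ is a finite-dimensional $\mathbb C$-subspace, then a general $e\in V$ satisfies $w(e)=\min_{g\in V}w(g)$ for all $w\in\operatorname{Sk}(\Theta)$.*
3. *There is an $N$-complement $\Theta_N$ such that $a_\Xi\le0$ on $\operatorname{Sk}(\Theta_N)$ for every $\Xi\in\frac1N|-NK_X|$.*

*Proof.* (1) On a dlt modification, the lc places are the monomial valuations at the strata. The special fibre is connected, and all its components are lc places. Every stratum is proper over $C$, so it contains a stratum lying in the special fibre. The assertions follow.

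(2) Take a log resolution of $(\mathcal X,Y+\Theta)$ that also resolves the linear system $V$. The moving part of a general member contains no stratum.

(3) Choose $V\ni1$ generating the $\mathcal O(C)$-module $H^0(\mathcal X,N\Theta)$. Put $\Theta_N=\Theta+\frac1N\operatorname{div}e$ for general $e\in V$. On the resolution in (2), the crepant pullback of each $Y+\Xi$ is $E+\frac1NM_\Xi$, where $E$ is fixed and $M_\Xi\ge0$ belongs to a free linear system. Taking $\Xi=\Theta$ shows that $E$ has coefficients at most $1$. By Bertini's theorem, $\Theta_N$ is a complement with the same lc places as $E$. ∎

Let $H\ge0$ be a free Cartier divisor on $X$, defining a contraction $X\to Z$. We call a complement $\Theta$ **adapted to $H$** if

- $\operatorname{Supp}H\subset\operatorname{Supp}\Theta$, and
- every $w\in\operatorname{Sk}(\Theta)$ agrees with $v$ on $\mathbb K(Z)$.

After a small $\mathbb Q$-factorialization and an $H$-MMP, which contracts no divisor, $H$ defines a contraction $\mathcal X\to\mathcal Z$ over $C$. Let $\zeta$ be the generic point of the special fibre of $\mathcal Z$. Then $\mathcal O_{\mathcal Z,\zeta}$ is the valuation ring of $v|_{\mathbb K(Z)}$. The only prime divisor vertical over $\mathcal Z$ whose image contains $\zeta$ is $Y$. We write "over $\zeta$" for "over a neighbourhood of $\zeta$".

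A finite base change $C'\to C$ is crepant for the pairs $(\mathcal X,Y+\Xi)$. So it preserves complements and the signs of the functions $a_\Xi$ on skeleta. It also preserves adaptedness, because the local ring of $\mathcal Z\times_CC'$ over $(\zeta,0')$ is a discrete valuation ring.

**Lemma 3.3 (gap lemma).** *There is $c=c(n,N)>0$, with $1/c\in\mathbb Z$, such that the following holds. Let $\mathcal X\to\mathcal Z$ be a contraction of a model over $C$, with $\zeta$ as above, and let $\Theta$ be an $N$-complement. Suppose that $\Xi\sim_{\mathbb R}-K_X$ is effective over $\zeta$ and that $a_\Xi\ge0$ on $\operatorname{Sk}(\Theta)$. Then*
$$(\mathcal X,\;Y+(1-t)\Theta+t\Xi)$$
*is lc over $\zeta$ for $0\le t\le c$.*

*Proof.* Apply (Q1) in dimension $n+1$ to
$$I=\{1\}\cup\{(1-1/b)\,i/N:\ b\ge1,\ 0\le i\le N\}.$$
Let $N_1$ be the resulting index, chosen divisible by $N$, and put $c=1/(N_1+1)$.

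Suppose that the largest $t$ for which the pair is lc over $\zeta$ satisfies $t<c$. Then this pair has an lc place $E$ over $\zeta$ with $a_\Xi(E)<0$. By Lemma 3.2(1), $a_\Theta(E)>0$.

Over $\zeta$, take a $\mathbb Q$-factorial modification $V\to\mathcal X$ on which $E$ is a divisor and which has no other exceptional divisor. Perturbing our lc pair towards $\Theta^\circ$ shows that $V$ exists and is of Fano type over $\mathcal Z$. Let $B$ be the strict transform of $Y+(1-c)\Theta$, with the coefficient of $E$ set to $1$. The crepant pullback of our lc pair is at least $B$. So (Q1) gives $B^+\ge B$ with $(V,B^+)$ lc and $N_1(K_V+B^+)\sim0$ over $\zeta$.

The coefficients of $B^+$ lie in $\frac1{N_1}\mathbb Z$, and $c<1/N_1$. Hence the pushforward of $B^+$ is at least $Y+\Theta$. The difference is effective, is numerically trivial over $\zeta$, and does not contain $Y$. It is therefore zero over $\zeta$. Thus $a_\Theta(E)=0$, a contradiction. ∎

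## 4. The main statement, and separation of valuations

Theorem A will follow from the next result, in which the weights $\lambda_i$ may be arbitrarily small.

**Theorem 4.1.** *Fix positive integers $n,q,l$ and $0<\alpha<1$. Let $(\mathcal X,\Delta)\to C$ be a log Fano family of relative dimension $n$ with $\alpha(Y,\Delta|_Y)>\alpha$. Suppose that on the generic fibre*
$$\Delta=\sum_{i=1}^q\lambda_i\Delta_i,\qquad\lambda_i>0,\qquad\sum\lambda_i=1,$$
*where $(X,\Delta_i)$ is lc, $l\Delta_i$ is integral, and $-l(K_X+\Delta_i)$ is Cartier and free. Then, after finite base change, there is an $N$-complement $\Theta$ with $(\mathcal X,Y+\Theta)$ plt, where $N$ depends only on $n,q,l,\alpha$.*

We keep these hypotheses until the theorem is proved. "Bounded" means bounded in terms of $n,q,l,\alpha$ and quantities already assumed bounded. Statements made "after finite base change" remain valid, with the same bounds, after any further one.

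Order the weights so that $\lambda_1\ge\dots\ge\lambda_q$. Choose $\Gamma_i\in|-l(K_X+\Delta_i)|$ and put
$$H_p=\Gamma_1+\dots+\Gamma_p,\qquad H_0=0,\qquad\Phi_i=\Delta_i+\tfrac1l\Gamma_i\in\tfrac1l|-lK_X|.$$
Each $H_p$ is free, and $H_q$ is ample. The pair $(X,\frac1q\sum\Delta_i)$ is klt, because $(X,\Delta)$ is. So for general $M\in|2H_q|$,
$$\Theta^{\rm gen}=\tfrac1q\sum\Delta_i+\tfrac1{2ql}M\in\tfrac1{2ql}|-2qlK_X|$$
is klt on the generic fibre. By (Q2), $X_{\overline{\mathbb K}}$ lies in a bounded family. Also $\operatorname{vol}(-K_X)\ge(ql)^{-n}$.

Call an effective integral divisor $G$ on $X$ *bounded* if $-eK_X-G$ is $\mathbb Q$-linearly equivalent to an effective divisor for a bounded $e$. Then $G$ has bounded degree on $X$. Its restriction to the special fibre of a model has bounded degree whenever that fibre lies in a bounded family. The divisors $H_p$ are bounded.

**Proposition 4.2.** *Let $\Theta$ be a complement of bounded index. Let $H$ be a bounded free divisor, with contraction $X\to Z$. There is a bounded $m$ such that, after finite base change, the divisorial points of $\operatorname{Sk}(\Theta)$ that agree with $v$ on $H^0(X,mH)$ have only finitely many restrictions to $\mathbb K(Z)$.*

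*Proof.* **Step 1: coordinates of bounded degree.** The varieties $X_{\overline{\mathbb K}}$, with the closed subsets $\operatorname{Supp}\Theta\cup\operatorname{Sing}X$, are geometric fibres of a fixed family of finite type over $\mathbb C$. Apply (Q5) and Noetherian induction to this family. We obtain finitely many weakly semistable families $(\mathcal W,\Sigma)\to T$ with $T$ projective, whose fibres over dense open subsets $T^\circ$ map birationally onto all our varieties.

Cover each $\mathcal W$ by finitely many open sets on which the relative log canonical sheaf has a generator
$$d\log z_1\wedge\dots\wedge d\log z_n.$$
Only finitely many rational functions $z_i$ occur. Choosing $T^\circ$ small enough in the induction, they restrict to functions on $X_{\overline{\mathbb K}}$ whose polar divisors have bounded degree.

After finite base change we have a map $C\to T$ such that $\mathcal W_C$ is birational to $\mathcal X$. The pair $(\mathcal W_C,\Sigma_C)$ is toroidal, where $\Sigma_C$ includes the special fibre. The crepant transform of $Y+\Theta$ has coefficients at most $1$, and nonpositive coefficients outside $\Sigma_C$. So every lc place of $(\mathcal X,Y+\Theta)$ is an lc place of $(\mathcal W_C,\Sigma_C)$.

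Let $w=\frac1e\operatorname{ord}_E\in\operatorname{Sk}(\Theta)$, where $e=\operatorname{ord}_E\pi$. Take a chart containing the generic point of its centre. Then $d\log\pi\wedge\bigwedge_i d\log z_i$ has a simple pole along $E$. Its residue is a constant multiple of $\bigwedge_i d\log\bar z_i'$, where $z_i'=z_i^e\pi^{-\operatorname{ord}_Ez_i}$. Hence the $\bar z_i'$ are algebraically independent. After extending $w$ to $\mathbb K(X)(\pi^{1/e})$, the functions
$$y_i=z_i\pi^{-w(z_i)}$$
have algebraically independent residues.

**Step 2: relations of bounded degree.** Let $d=\dim Z$. We may assume $d>0$. Let $R$ be the sum of the polar divisors of the $z_i$. For $J\subset\{1,\dots,n\}$ with $|J|=n-d+1$, consider
$$\bigoplus_{\beta\in\{0,\dots,m\}^J}H^0(X,mH)\longrightarrow H^0(X,m(H+R)),\qquad(g_\beta)\mapsto\sum g_\beta z^\beta.$$
The source has dimension at least $(m+1)^{n-d+1}\binom{m+d}{d}\ge m^{n+1}/d!$. The target has dimension at most a bounded multiple of $m^n$. So for a bounded $m$ there is a nontrivial relation $\sum g_\beta z^\beta=0$ for every $J$.

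**Step 3: finiteness.** Fix an $\mathcal O_{C,0}$-basis $h_1,\dots,h_r$ of $\{h\in H^0(X,mH):v(h)\ge0\}$. Suppose that $w=v$ on $H^0(X,mH)$. Let $F_w$ be the field generated over $\mathbb C$ by the $w$-residues of the $h_i$.

Rewrite the relation for $J$ as $\sum\pi^{b_\beta}g'_\beta y^\beta=0$, where $g'_\beta\in H^0(X,mH)$ and $v(g'_\beta)=w(g'_\beta)=0$. The terms with least $b_\beta$ give a nontrivial relation over $F_w$ among the $\bar y_i$ with $i\in J$.

Thus $F_w(\bar y_1,\dots,\bar y_n)$ has transcendence degree at most $n-d$ over $F_w$. It follows that some $d$ of the $h_i$ have algebraically independent $w$-residues. On the field they generate over $\mathbb K$, the valuation $w$ is the Gauss valuation. The field $\mathbb K(Z)$ is finite over this subfield. There are finitely many choices of the $d$ elements, and finitely many extensions of each Gauss valuation. ∎

## 5. Sections of bounded degree along a fibration

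The aim of this section is Proposition 5.4. We prove it by comparing $\mathcal X$ with another model whose special fibre is known to be bounded.

**Lemma 5.1.** *Let $\Theta$ be a complement of bounded index $N$. After finite base change there is a model $\mathcal X'$, with special fibre $Y'$ and with generic fibre isomorphic to $X$ in codimension one, such that:*

1. *$(\mathcal X',Y'+\Theta)$ is crepant birational to $(\mathcal X,Y+\Theta)$;*
2. *$\mathcal X'$ has a complement $\Theta^\circ$ of bounded index with $(\mathcal X',Y'+\Theta^\circ)$ plt.*

*Proof.* By ACC, choose a rational $0<\epsilon<1/2$, depending only on $n,N$, with this property: in dimension $n+1$, no lc threshold of a divisor with coefficients in $\frac1N\mathbb Z$, with respect to a reduced boundary, lies in $[1-2\epsilon,1)$.

Let $X^a$ be the anticanonical model of $X$. The divisor $\Lambda=(1-\epsilon)\Theta+\epsilon\Theta^{\rm gen}$ defines a klt Calabi–Yau pair of bounded index on $X$, and hence on $X^a$. Identify $\overline{\mathbb K}$ with $\mathbb C$ as an abstract field, and apply Lemma 3.3 to the constant family with fibre $(X^a_{\overline{\mathbb K}},\Lambda)$. Its skeleton is a single point, at which every $a_\Xi$ vanishes. We get a rational $0<c\le\epsilon$, bounded below, with
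$$\alpha\big(X^a_{\overline{\mathbb K}},(1-c)\Lambda\big)\ge1.$$

By (Q4), after finite base change this pair extends to a log Fano family $(\mathcal X^a,(1-c)\Lambda)$ with K-semistable special fibre $Y^a$. Since $\Lambda\sim_{\mathbb Q}-K_{\mathcal X^a}$, the divisor $-K_{\mathcal X^a}$ is $\mathbb Q$-Cartier and ample. The pair $(\mathcal X^a,Y^a+(1-2\epsilon)\Theta)$ is lc. By the choice of $\epsilon$, so is $(\mathcal X^a,Y^a+\Theta)$.

The pluricanonical forms defining $(\mathcal X^a,Y^a+\Theta)$ and $(\mathcal X,Y+\Theta)$ differ by a power of $\pi$. So their log discrepancy functions differ by a constant multiple of $w(\pi)$. Both functions are nonnegative. Evaluating at $Y$ and $Y^a$ shows that the constant is zero.

We have $\delta(Y^a)\ge c$ and $(-K_{Y^a})^n=\operatorname{vol}(-K_X)\ge(ql)^{-n}$. By (Q2) and (Q3), $-MK_{Y^a}$ is very ample for a bounded $M\ge2$. Lifting a general member by Lemma 3.1 gives an $M$-complement $\Theta^\circ$ with $(\mathcal X^a,Y^a+\Theta^\circ)$ plt.

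Since $H^0(X^a,-MK_{X^a})=H^0(X,-MK_X)$, the crepant transform of $\Theta^\circ$ on $X$ is effective. We can therefore extract the divisors contracted by $X\dashrightarrow X^a$. This gives $\mathcal X'$. ∎

The next lemma describes the relative position of two models by lc places. A bar denotes restriction to $Y'$.

**Lemma 5.2.** *Let $\mathcal X'$ be a model with generic fibre $X'$, special fibre $Y'$ and complement $\Theta$. Put $u=\operatorname{ord}_{Y'}$. Let $v\in\operatorname{Sk}(\Theta)$ be divisorial with value group $\mathbb Z$, and let $D\ge0$ be an integral divisor on $X'$. There is a function*
$$\nu=\min_j\,(w_j+c_j)$$
*on $\mathbb C(Y')$ with the properties below. Here the minimum is over a nonempty finite set, each $w_j$ is trivial or an lc place of $(Y',\Theta|_{Y'})$, and $c_j\in\mathbb Z$.*

1. *If $\operatorname{Supp}D'\subset\operatorname{Supp}\Theta$, $s\in H^0(X',D+D')$ and $u(s)=0$, then $v(s)\le\nu(\bar s)$.*
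2. *If $s\in H^0(X',D)$ and $u(s)=0$, then some $s'\in H^0(X',D)$ satisfies $u(s')=0$, $\bar s'=\bar s$ and $v(s')=\nu(\bar s)$.*

*Proof.* If $u=v$, take the trivial valuation. Otherwise put
$$S=\operatorname{Spec}\mathcal O(C)[\sigma,\tau]/(\sigma\tau-\pi),\qquad\mathfrak X_0=\mathcal X'\times_CS.$$
Let $\mathfrak Y=\operatorname{div}\sigma\cong Y'\times\mathbb A^1_\tau$ and $\mathfrak U=\operatorname{div}\tau$. Each of the open sets $\{\sigma\ne0\}$ and $\{\tau\ne0\}$ is $\mathcal X'\times\mathbb G_m$. With $\Theta^\circ$ as in the definition of a model, set
$$B_\epsilon=(1-\epsilon)(\Theta+\mathfrak U)+\epsilon\Theta^\circ.$$
The pair $(\mathfrak X_0,\mathfrak Y+B_\epsilon)$ is Calabi–Yau over $S$. It is plt for $0<\epsilon\le1$ by inversion of adjunction, and hence lc for $\epsilon=0$.

On $\{\sigma\ne0\}$, the product of the divisor of $v$ with $\mathbb G_m$ defines an exceptional divisor $\mathfrak V$. It is an lc place for $\epsilon=0$. Using a small $\epsilon>0$, extract it on a $\mathbb Q$-factorial variety of Fano type over $S$. There $\operatorname{div}\tau=\mathfrak U+\mathfrak V$.

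Run a $\mathfrak U$-MMP over $S$. It can contract only $\mathfrak U$, and it does so. Otherwise $-\mathfrak V\equiv\mathfrak U$ would become nef, which is impossible on a general fibre over $\{\tau=0\}$, since that fibre is connected.

The prime divisors of the resulting variety are $\mathfrak V$ and those of $\{\tau\ne0\}\subset\mathfrak X_0$. So the sections of the strict transform of $D$ are the finite sums
$$\sum_i s_i\tau^{-i},\qquad s_i\in H^0(X',D),\quad u(s_i)\ge0,\quad v(s_i)\ge i.\tag{2}$$
Next run a $D$-MMP over $S$. It contracts only components of $D$ and preserves (2). It ends with a variety $\mathfrak X$ on which $D$ is nef.

On $\mathfrak X$, the divisor $\mathfrak Y=\operatorname{div}\sigma$ is normal, because the plt property is preserved. By adjunction, $(\mathfrak Y,\Theta|_{\mathfrak Y}+\operatorname{div}\tau)$ is lc and crepant birational to
$$\big(Y'\times\mathbb A^1,\ \Theta|_{Y'}\times\mathbb A^1+Y'\times0\big).$$
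Let $E_j$ be the components of $\operatorname{div}(\tau|_{\mathfrak Y})$. Log canonicity shows that $\operatorname{ord}_{E_j}\tau=1$, that $E_j\not\subset\operatorname{Supp}\Theta$, and that $E_j$ is an lc place of the product pair. So $E_j$ is monomial on a product log resolution. Its restriction $w_j$ to $\mathbb C(Y')$ is therefore trivial or an lc place. Put $c_j=\operatorname{mult}_{E_j}(D|_{\mathfrak Y})$.

For the first assertion, $s\tau^{-v(s)}$ is a section of $D+D'$ on $\mathfrak X$. Restrict it to $\mathfrak Y$. As $D'$ contains no $E_j$, we get $w_j(\bar s)-v(s)+c_j\ge0$ for all $j$.

For the second, put $\lambda=\nu(\bar s)$. The function $s$ is a section of $D$ away from $\mathfrak V$. By the definition of $\lambda$, the function $\bar s\tau^{-\lambda}$ is a section of $D|_{\mathfrak Y}$. By Lemma 3.1 it lifts to a sum (2). Take $s'=s_\lambda$. Then $v(s')\ge\lambda$, and equality follows from the first assertion. ∎

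**Lemma 5.3.** *Let $(V,\Lambda,G,H)$ range over a bounded set, where $V$ is of Fano type, $(V,\Lambda)$ is lc with coefficients in a fixed finite set, and $G,H$ are effective integral $\mathbb Q$-Cartier divisors. Suppose that $H$ is semiample, with contraction $V\to Z$ and generic fibre $V_\eta$. Suppose that all lc places of $(V,\Lambda)$ are trivial on $F=\mathbb C(Z)$.*

*Then there is a uniform $t$ such that every subspace*
$$W'=\{s\in H^0(V_\eta,G):w_j(s)\ge b_j\text{ for all }j\},$$
*with $w_j$ lc places and $b_j\in\mathbb R$, is spanned over $F$ by its elements in $H^0(V,G+tH)$.*

*Proof.* Take log resolutions $\mu$ in a bounded family. By (Q3), a bounded multiple $IH$ is free. Replace $G$ by $\lfloor\mu^*G\rfloor$ and $H$ by $\mu^*(IH)$. These have bounded degree, since $G$ and $H$ are bounded above by hypersurface sections of bounded degree. We may thus assume that $V$ is smooth, that $H$ is free, and that the lc places are the monomial valuations of a reduced snc divisor $\Sigma$. All strata of $\Sigma$ dominate $Z$.

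By Noetherian induction, it suffices to treat the members over a dense open subset of an irreducible parameter space $T$. We may also pass to a generically finite cover of $T$. So assume that $T$ is affine, that $(\mathcal V,\Sigma)\to T$ is relatively snc, and that its strata have irreducible fibres. Assume also that $H$ defines a contraction $f:\mathcal V\to\mathcal Z$ which restricts to the given one on each member. The monomial valuations of all members are then identified with a single cone complex.

For $0\ne s\in H^0(V_\eta,G)$, define the function $\varphi_s(w)=w(G+\operatorname{div}s)$ on this complex. We claim that, after shrinking $T$, only finitely many functions $\varphi_s$ occur.

Choose a dense open $U\subset\mathcal Z$ over which $(\mathcal V,\Sigma)$ is relatively snc, and over which $f_*\mathcal O(G)$ is free and commutes with base change. Shrink $T$ so that $U$ meets every fibre. Each $s$ determines a point, with residue field $F$, of the projective bundle of sections over $U$.

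At the generic point of a stratum with equations $y_1,\dots,y_r$, a local equation of a nonzero section is a finite sum $\sum_{\beta\in A}e_\beta y^\beta$ with units $e_\beta$. Its monomial valuation is $\min_{\beta\in A}\langle w,\beta\rangle$. Such an expression over the generic point of a subvariety of the projective bundle spreads out over a dense open subset of that subvariety. Noetherian induction on the bundle proves the claim.

Now let $W'\ne0$ be as in the statement, and let $s_0$ be a general $\mathbb C$-linear combination of an $F$-basis. As in Lemma 3.2(2), $\varphi_{s_0}=\min_{s\in W'}\varphi_s$. Hence
$$W'=\{s:\varphi_s\ge\varphi_{s_0}\}=H^0(V_\eta,\mathcal O(G)\otimes\mathcal J).$$
Here $\mathcal J$ is the ideal on $\mathcal V$ defined by the conditions $w(h)\ge\varphi_{s_0}(w)$. It is locally generated by monomials in the equations of $\Sigma$, so it restricts to the corresponding ideal on each member.

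Only finitely many $\mathcal J$ occur. Choose $t$ so that all the sheaves $f_*(\mathcal O(G+tH)\otimes\mathcal J)$ are globally generated. Shrink $U$ and $T$ so that they commute with base change over $U$. Their global sections then span the spaces $W'$. ∎

**Proposition 5.4.** *Let $H$ be a bounded free divisor on $X$, with contraction $X\to Z$ and generic fibre $X_\eta$. Let $\Theta$ be a complement of bounded index adapted to $H$. After finite base change, the following holds for every divisor $G$ linearly equivalent to a bounded divisor.*

*There are a bounded $t$ and a $\mathbb K(Z)$-basis $e_1,\dots,e_r$ of $H^0(X_\eta,G)$ such that $e_i\in H^0(X,G+tH)$ and*
$$v\Big(\sum g_ie_i\Big)=\min_i v(g_i)\qquad\text{for all }g_i\in\mathbb K(Z).\tag{3}$$

*Proof.* The statement is invariant under linear equivalence, so assume that $G$ is effective and bounded. Take $\mathcal X'$ and $\Theta^\circ$ from Lemma 5.1. After a small modification, $\mathcal X'$ is $\mathbb Q$-factorial and $H$ defines a contraction $\mathcal X'\to\mathcal Z'$. Run a $G$-MMP over $\mathcal Z'$. This preserves $H^0(X_\eta,G)$ and all the spaces $H^0(X,G+tH)$. So we may assume that $G$ is nef over $\mathcal Z'$.

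The pair $(Y',\Theta^\circ|_{Y'})$ is still klt of bounded index. By (Q2), $Y'$ is bounded, together with the restrictions of $\Theta,\Theta^\circ,G,H$.

The valuation $u=\operatorname{ord}_{Y'}$ lies in $\operatorname{Sk}(\Theta)$, so $u=v$ on $\mathbb K(Z)$. Let $F$ be the residue field of this restriction. As $\mathcal X'\to\mathcal Z'$ has connected fibres, $F$ is the function field of the base of the contraction defined by $H|_{Y'}$.

*All lc places of $(Y',\Theta|_{Y'})$ are trivial on $F$.* Let $g\in\mathbb K(Z)$ have $u(g)=0$. By adaptedness and Lemma 3.2(1), $g$ has order zero at every lc place of $(\mathcal X',Y'+\Theta)$. Thus both sub-pairs $(\mathcal X',Y'+\Theta\pm\epsilon\operatorname{div}g)$ are lc for small $\epsilon$. Adjunction to $Y'$ gives the assertion.

*The divisor $G+tH$ is nef on $Y'$ for a bounded $t$.* On a bounded log resolution one sees that $(Y',(\Theta^\circ+\epsilon G)|_{Y'})$ is klt for some $\epsilon>0$ bounded below. By the cone theorem, each $G$-negative extremal ray of $Y'$ contains a curve $\gamma$ with $-\epsilon G\cdot\gamma\le2n$. This curve is not contracted to $\mathcal Z'$. So $H\cdot\gamma\ge1/I$, where $I$ is the bounded Cartier index of $H|_{Y'}$. Any $t\ge2nI/\epsilon$ works.

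Choose such a $t$ that is also valid in Lemma 5.3. Put $D=G+tH$, and take $\nu$ from Lemma 5.2. The sets $\{\nu\ge\lambda\}$ filter $\overline W=H^0(Y'_\eta,G)$ by $F$-subspaces. By Lemma 5.3, $\overline W$ has a basis $\bar s_1,\dots,\bar s_r\in H^0(Y',D)$ compatible with this filtration. Put $\nu_i=\nu(\bar s_i)$. By Lemmas 3.1 and 5.2(2), there are lifts $s_i\in H^0(X,D)$ with $v(s_i)=\nu_i$. Set $e_i=\pi^{-\nu_i}s_i$.

Since $v(e_i)=0$, it suffices for (3) to show that $v(\sum g_ie_i)\le0$ when the $g_i$ are zero or $v$-units, not all zero. Multiplying by a common unit of $\mathbb K(Z)$, we may assume that $g_i\in H^0(X,t'H)$ for some $t'$. Put
$$\lambda=\max\{\nu_i:g_i\ne0\},\qquad s=\pi^\lambda\sum g_ie_i\in H^0(X,D+t'H).$$
Then $u(s)=0$ and $\bar s=\sum_{\nu_i=\lambda}\bar g_i\bar s_i$, so $\nu(\bar s)=\lambda$. Because $\operatorname{Supp}H\subset\operatorname{Supp}\Theta$, Lemma 5.2(1) gives $v(s)\le\lambda$. This proves (3).

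In particular the $e_i$ are independent. They form a basis, since $r=\dim_F\overline W\ge\dim_{\mathbb K(Z)}H^0(X_\eta,G)$ by semicontinuity. ∎

## 6. Proof of boundedness

*Proof of Theorem 4.1.* We show by induction on $p$ that, after finite base change, there is a complement of bounded index adapted to $H_p$. For $p=0$ any complement is adapted, and (Q1) supplies one. For $p=q$ the divisor $H_q$ is ample, so the skeleton is $\{v\}$. By Lemma 3.2(1) the pair is then plt, as required.

Let $\Theta$ be adapted to $H=H_{p-1}$. Average it with the complement of Lemma 3.2(3), taken for an index divisible by $l$. It remains adapted, and now
$$a_{\Phi_i}\le0\quad\text{on }\operatorname{Sk}(\Theta)\text{ for all }i.\tag{4}$$
Choose a bounded index $N$ of $\Theta$ with $l\mid N$ and $H\le N\Theta$. Let $c=c(n,N)$.

Apply Proposition 4.2 to $(\Theta,H_p)$ to get $m$. Make the base changes required by that proposition and by Proposition 5.4 for $(\Theta,H)$.

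**Claim.** *There is a bounded $N'$ such that for every $H'\in|2mH_p|$ there is an $N'$-complement $\Psi\ge\frac1{N'}H'$.*

**Step 1: using the α-invariant.** We have
$$L:=-K_{\mathcal X}-\Delta\sim_{\mathbb R}\tfrac1l\sum\lambda_i\Gamma_i\ \ge\ \tfrac{\lambda_p}{l}H_p.$$
So $L\sim_{\mathbb R}\Gamma$ for an effective $\Gamma\ge\frac{\lambda_p}{2ml}H'$ not containing $Y$. By the hypothesis on $\alpha$ and inversion of adjunction, $(\mathcal X,Y+\Delta+\alpha\Gamma)$ is plt. Adding a general effective divisor in the ample class $(1-\alpha)L$, we obtain $\Xi\sim_{\mathbb R}-K_X$ with
$$a_\Xi\ge0,\qquad\Xi\ge\Delta+\frac{\alpha\lambda_p}{2ml}H'.$$

**Step 2: removing the factor $\lambda_p$.** Pass to a $\mathbb Q$-factorial small modification on which $H$ defines a contraction $\mathcal X\to\mathcal Z$, with $\zeta$ as in §3. Put
$$\mu=\sum_{i\ge p}\lambda_i\le q\lambda_p,\qquad\Xi'=\frac1\mu\Big(\Xi-\sum_{i<p}\lambda_i\Phi_i\Big)\sim_{\mathbb R}-K_X.$$
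By (4), $a_{\Xi'}\ge0$ on $\operatorname{Sk}(\Theta)$. For $i<p$, the divisor $\Gamma_i\le H$ is vertical over $\mathcal Z$ and does not contain $Y$. It is therefore zero over $\zeta$. Hence
$$\Xi'\ge\frac{\alpha}{2mlq}H'\quad\text{over }\zeta.$$
By Lemma 3.3, $(\mathcal X,Y+(1-c)\Theta+c\Xi')$ is lc over $\zeta$.

**Step 3: bounding the index.** Fix a bounded integer $b\ge2mlq/(c\alpha)$, and apply (Q1) over $\zeta$ to $Y+\frac1bH'$. We obtain a complement over $\zeta$ of bounded index $N_1$. We take $N_1$ divisible by $bN$ and at least $2mlq$. Over $\zeta$, this complement has the form
$$Y+\Theta+\tfrac1{N_1}\operatorname{div}g.$$
Put $G=N_1\Theta-H'$. Then $g\in H^0(X_\eta,G)$ and $v(g)=0$. All points of $\operatorname{Sk}(\Theta)$ are centred over $\zeta$, so log canonicity and (1) give
$$w(g)\le0\quad\text{for all }w\in\operatorname{Sk}(\Theta).$$

**Step 4: bounding the degree along the base.** The divisor $G$ is linearly equivalent to the bounded effective divisor
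$$2ml\sum_{i\le p}\Delta_i+(N_1-2mlp)\Phi_1.$$
Take $t$ and $e_1,\dots,e_r$ from Proposition 5.4, and write $g=\sum g_ie_i$. By (3) and adaptedness, $w(g_i)=v(g_i)\ge0$ on $\operatorname{Sk}(\Theta)$. Hence $\min_iw(e_i)\le w(g)\le0$ there.

By Lemma 3.2(2), a general $\mathbb C$-linear combination $e$ of the $e_i$ has $v(e)=0$ and $w(e)\le0$ on $\operatorname{Sk}(\Theta)$. Put $N_2=N_1+tN$ and
$$\Xi''=\Theta+\tfrac1{N_2}\operatorname{div}e.$$
Since $e\in H^0(X,G+tH)$ and $H\le N\Theta$, we have $\Xi''\ge\frac1{N_2}H'$ on all of $X$. By (1), $a_{\Xi''}\ge0$ on $\operatorname{Sk}(\Theta)$.

Now apply Lemma 3.3 to $\mathcal X\to C$. It shows that $\Psi=(1-c)\Theta+c\Xi''$ is a complement. This proves the Claim with $N'=N_2/c$.

**End of the induction.** Take $\Theta_{N'}$ from Lemma 3.2(3), and let $w\in\operatorname{Sk}(\Theta_{N'})$. Let $h\in H^0(X,mH_p)$ have $v(h)=0$. Apply the Claim to $H'=2mH_p+\operatorname{div}h$. Both divisors $H'\pm\operatorname{div}h$ are effective, so both $\Psi\pm\frac1{N'}\operatorname{div}h$ lie in $\frac1{N'}|-N'K_X|$. Therefore
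$$a_\Psi(w)\mp\tfrac1{N'}w(h)\le0.$$
As $a_\Psi(w)\ge0$, we get $w(h)=0$. Rescaling by powers of $\pi$, we conclude that $w=v$ on $H^0(X,mH_p)$.

Let $\Psi_0$ be given by the Claim for $H'=2mH_p$, and put
$$\Theta^+=\tfrac13(\Theta+\Theta_{N'}+\Psi_0).$$
This complement has bounded index, and its support contains $H_p$. Let $X\to Z_p$ be the contraction defined by $H_p$. By Proposition 4.2, the divisorial points of $\operatorname{Sk}(\Theta^+)$ have finitely many restrictions to $\mathbb K(Z_p)$. By density, continuity and connectedness (Lemma 3.2(1)), all points of $\operatorname{Sk}(\Theta^+)$ have the same restriction. Since $v$ is one of them, $\Theta^+$ is adapted to $H_p$. ∎

*Proof of Theorem A.* Consider a log Fano family at $x$ defining a member $(Y;B_1,\dots,B_k)$ of $\mathcal B[\alpha]$. Its geometric generic fibre is isomorphic, as an abstract scheme with divisors, to a very general closed fibre. So it satisfies the same bounds as the members of $\mathcal B$.

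By Carathéodory's theorem, $x$ is a convex combination, with positive weights, of $q\le k+1$ vertices $a_i$ of $\overline{\operatorname{LF}(X)}$. By (Q3) these vertices lie in a fixed finite set of rational points. Each $(X,D(a_i))$ is lc with nef anticanonical class. Again by (Q3), there is a uniform $l$ such that $lD(a_i)$ is integral and $-l(K_X+D(a_i))$ is Cartier and free.

After decreasing $\alpha$, Theorem 4.1 applies. Base change does not alter the special fibre. By adjunction, $Y$ carries a klt Calabi–Yau boundary of bounded index. So $Y$ is bounded by (Q2).

It remains to bound the $B_j$. The ample Cartier divisor $H_q$ and the divisors $D_j$ have bounded degree for the very ample divisor $A$ on $X_{\overline{\mathbb K}}$. Thus $rA-H_q$ and $rA-D_j$ are linearly equivalent to effective divisors for a bounded $r$. In particular $H_q^{n-1}\cdot A\le r^{n-1}A^n$. By Siu's inequality, $eH_q-rA$ is big for a bounded $e$. Hence $-eqlK_X-D_j$ is big, so $D_j$ is a bounded divisor. Therefore $B_j$ has bounded degree on $Y$. ∎

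## 7. The chamber decomposition

**Lemma 7.1.** *Let $\mathcal B'$ be a bounded set of couples. There is a finite partition of $[0,1]^k$ into relatively open rational polytopes $\Pi$ such that each of the following is independent of $x\in\Pi$:*

1. *the set $\{j:x_j=0\}$;*
2. *whether a given member of $\mathcal B'$ is log Fano at $x$;*
3. *whether a given family over a pointed curve, with all fibres in $\mathcal B'$, is a log Fano family at $x$ near $0$.*

*Proof.* By (Q3), only the third item needs proof. Let $Q$ be the set of $x$ at which a given family is log Fano near $0$. Suppose that $Q\ne\emptyset$, so that $\mathcal X$ is a model. Put $Q_0=\operatorname{LF}(X)\cap\operatorname{LF}(Y)$ and $L_x=-K_{\mathcal X}-\mathcal D(x)$. Then $Q$ is the intersection of $Q_0$ with the rational affine subspace where $L_x$ is $\mathbb R$-Cartier. So $Q$ is determined by $Q_0$ and $Q\cap\mathbb Q^k$.

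We claim that a rational $x\in Q_0$ lies in $Q$ exactly when $(L_x|_X)^n=(L_x|_Y)^n$. This is a form of Kollár's numerical criterion [K23, Chapter 5]. Necessity is clear.

For sufficiency, take the small modification $\mu:\mathcal X'\to\mathcal X$ on which the strict transform $L'$ of $L_x$ is $\mathbb Q$-Cartier and $\mu$-ample. Its special fibre $Y'$ is normal and birational to $Y$. By the negativity lemma, $L'|_{Y'}=\mu^*(L_x|_Y)-E$ with $E\ge0$ exceptional. If $\mu$ is not an isomorphism near $Y$, then $E\ne0$. Since $L_x|_Y$ is ample, subtracting $E$ strictly decreases the volume [FKL]. Semicontinuity then gives
$$(L_x|_X)^n\le\operatorname{vol}(L'|_{Y'})<(L_x|_Y)^n.$$
This proves the claim.

By (Q3), there are finitely many possibilities for $Q_0$ and for the two volume polynomials. Hence there are finitely many sets $Q$. Take a common refinement. ∎

*Proof of Theorem B.* The set $\mathcal B'=\mathcal B\cup\mathcal B[1/(2n+2)]$ is bounded by Theorem A. It contains all degenerations of members of $\mathcal B$ with $\delta\ge1/2$. Fix a cell $\Pi$ of Lemma 7.1 for $\mathcal B'$ and a rational point $x^0\in\Pi$. We consider only couples that are log Fano on $\Pi$. By (Q3), choose $m$ so that $mx^0$ is integral and $-m(K_X+D(x^0))$ is very ample for all such members of $\mathcal B'$.

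**Step 1: finitely many polynomials.** Embed the members of $\mathcal B$ by these complete linear systems, using all choices of basis. Only finitely many ambient spaces $\mathbb P^r$, Hilbert polynomials and degrees of the $D_j$ occur. Fix one choice. An embedded couple is then a point $z$ of a product of a Hilbert scheme and Chow varieties. Embed this product $GL_{r+1}$-equivariantly in a projective space $\mathbb P(V)$.

In the cocharacter space $\mathbb R^{r+1}$ of the diagonal torus, take the coordinate hyperplanes and the hyperplanes on which two distinct weights of $V$ agree. They cut out finitely many relatively open pointed rational cones $\rho$. For every $z$, the limit
$$z_\rho=\lim_{t\to0}\xi(t)z$$
is the same for all integral $\xi\in\rho$. It is fixed by the subtorus corresponding to the span of $\rho$.

Call $(z,\rho)$ *admissible* if $z_\rho$ is a member $(Y;B_1,\dots,B_k)$ of $\mathcal B'$ that is log Fano on $\Pi$. Each integral $\xi\in\rho$ then gives a test configuration with central fibre $Y$. On it, $-m(K_{\mathcal X}+\mathcal D(x^0))\sim\mathcal O(1)$, because this holds away from the principal prime divisor $Y$. So it is special at $x^0$. By Lemma 7.1 it is special at every $x\in\Pi$.

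Its Futaki invariant is a positive multiple of
$$R_{Y,\xi}(x)=-\big(-K_{Y_\xi/\mathbb P^1}-B_\xi(x)\big)^{n+1},$$
where $(Y_\xi,B_\xi)\to\mathbb P^1$ is the compactified product test configuration of the central fibre. This is a polynomial on $\Pi$ with rational coefficients. It is defined for all integral $\xi$ in the span of $\rho$, and it is linear in $\xi$. For rational $x$ these are the standard properties of the Futaki character. They extend to real $x$ by continuity.

Let $\mathcal R_X$ be the set of polynomials $R_{Y,\xi}$, where $(z,\rho)$ is admissible, $z$ represents the given couple $X$, and $\xi$ is the primitive generator of an extremal ray of $\overline\rho$. Only finitely many such $\xi$ occur. Hence the bundles $Y_\xi$, with their boundary divisors, form a bounded set. By (Q3), all the sets $\mathcal R_X$ lie in a single finite set $\mathcal R$ of polynomials on $\Pi$.

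**Step 2: detecting instability.** Write $\delta(x)=\delta(X,D(x))$ and
$$U_X=\{x\in\Pi:R(x)<0\text{ for some }R\in\mathcal R_X\}.$$
We claim that
$$\{x\in\Pi:\tfrac12\le\delta(x)<1\}\ \subset\ U_X\ \subset\ \{x\in\Pi:\delta(x)<1\}.\tag{5}$$

If $R_{Y,\xi}(x)<0$ on an extremal ray of $\overline\rho$, then by linearity it is negative at some integral point of $\rho$. The corresponding special test configuration destabilizes $(X,D(x))$. This proves the second inclusion.

Suppose that $1/2\le\delta(x)<1$. By (Q4) there is a special test configuration with negative Futaki invariant and central fibre in $\mathcal B'$. By Lemma 7.1 it is also special at $x^0$. By Lemma 3.1, $-m(K_{\mathcal X}+\mathcal D(x^0))$ is a relatively very ample line bundle whose sections commute with base change. So this test configuration comes from an admissible $(z,\rho)$ and an integral $\xi\in\rho$. By linearity, $R_{Y,\cdot}(x)$ is negative on some extremal ray of $\overline\rho$. This proves the first inclusion.

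**Step 3: K-semistability.** The function $\delta$ is continuous on $\Pi$. Indeed, if $x'$ is close to $x$, each of the two is $(1-\epsilon)$ times the other plus $\epsilon$ times a point of $\Pi$, with $\epsilon$ small. Log discrepancies are positive and affine in $x$. The integral $\int_0^\infty\operatorname{vol}(L-tE)\,dt$ is monotone and homogeneous in $L$. So both quantities change by factors close to $1$, uniformly in $E$.

By cylindrical decomposition [BCR, §2.3], partition $\Pi\cap P$ into finitely many semi-algebraic cells over $\mathbb Q$ on which every $R\in\mathcal R$ has constant sign. A cell is either contained in $U_X$ or disjoint from it.

In the first case, $(X,D(x))$ is K-unstable on the whole cell. In the second case, (5) shows that $\delta$ avoids $[1/2,1)$ on the cell. As the cell is connected, either $\delta\ge1$ everywhere on it or $\delta<1/2$ everywhere on it. So K-semistability is constant on each cell.

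**Step 4: K-polystability.** Apply Steps 1–3 to the bounded set $\mathcal B\cup\widehat{\mathcal B}$. Let $x,x'$ lie in one of the resulting cells, and let a member of $\mathcal B$ be K-polystable at $x$. It is K-semistable at $x'$.

Take a special test configuration at $x'$ with K-semistable central fibre. This fibre lies in $\widehat{\mathcal B}$, so it is also K-semistable at $x$. By Lemma 7.1 the test configuration is special at $x$. It is therefore induced by a one-parameter subgroup of $\operatorname{Aut}(X,D(x))$.

This connected group preserves each component of each $D_j$ with $x_j>0$. By Lemma 7.1(1), it preserves $D(x')$. So the test configuration is of product type at $x'$, and $(X,D(x'))$ is K-polystable. ∎

*Proof of Corollary C.* The completion $\widehat{\mathcal G}$ of [LZ] is bounded by Theorem A. Take the partition constructed above for $\widehat{\mathcal G}$.

The reduced moduli functor at $x$ consists of families over reduced bases, with fibres in $\widehat{\mathcal G}$, satisfying two conditions. The fibres must be K-semistable log Fano at $x$, and $K_{\mathcal X/S}+\mathcal D(x)$ must be $\mathbb R$-Cartier.

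The first condition is constant on each cell by Theorem B. Given the first, the second is constant over smooth curves by Lemma 7.1. It is then constant over reduced bases by the valuative criterion [K23, Corollary 4.35], as in [LZ, §9.2]. So the functor, and hence its good moduli space, is constant on each cell. ∎
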